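# Global regularity for the energy-supercritical viscous wave equation, and a sharp viscosity threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_{tt}-\Delta u+\mu\sqrt{-\Delta}\,u_t+\nabla F(u)=0$ with $F$ convex. Large-data global regularity was known up to the energy-critical power. We prove a monotonicity formula that goes beyond the scaling of the energy. It shows that the defocusing viscous wave equation ($\mu=1$) is globally regular on $\mathbb R^3$ and $\mathbb R^4$ for every power. For $\mu\ge\sqrt2$ we obtain global regularity in every dimension $d\geq 3$ and for every convex potential, with no growth condition. The constant $\sqrt2$ is sharp: for each $0<\mu<\sqrt2$ we construct a convex system in high dimension that blows up in finite time.

## 1. Introduction

Let $d\ge3$ and $\mu>0$. Let $\Omega$ be $\mathbb T^d$, or any open subset of $\mathbb R^d$ with Dirichlet conditions, including $\mathbb R^d$ itself. Let $D=\sqrt{-\Delta}$ be the spectral square root. We consider $\mathbb R^m$-valued solutions of

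$$\mathcal Lu+\nabla F(u)=0,\qquad \mathcal L=\partial_t^2+\mu D\partial_t-\Delta,\qquad (u,u_t)|_{t=0}=(u_0,u_1)\in H^1_0\times L^2. \tag{1}$$

For $\mu=1$ and $\nabla F(u)=u^k$, this is the viscous nonlinear wave equation of Kuan and Čanić [KC]. Its critical Sobolev index is $s_c=\frac d2-\frac2{k-1}$. When $s_c>1$, the energy

$$E=\int \tfrac12|u_1|^2+\tfrac12|\nabla u_0|^2+F(u_0)$$

is supercritical. The basic question is whether large smooth data still have global smooth solutions.

### Previous results

Norm inflation in $\mathcal H^s=H^s\times H^{s-1}$ was proved for $0<s<s_c$ in [KC], and for $s<\min(s_c,0)$ by de Roubin and Okamoto [dRO]. The global results of [KOC, L] concern $d=2$, where every power is energy-subcritical.

For $d=3$, the best large-data result I know is due to Savostianov and Zelik [SZ], who treated the energy-critical quintic power; see [S] for unbounded domains. They conjectured that this power is the critical one for (1), while noting that a hidden Lyapunov functional had not been excluded. For the stronger damping $(-\Delta)^\gamma u_t$, Kalantarov and Zelik [KZ] reach all powers if $\frac34\le\gamma\le1$. For $\frac12<\gamma<\frac34$ they reach powers below $\frac{3+4\gamma}{3-4\gamma}$, an exponent that reduces to $5$ at $\gamma=\frac12$.

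Without damping, Colombo and Haffter [CH] reach the power $5+\varepsilon$ in $\mathbb R^3$, with $\varepsilon$ depending on the size of the data. Blow-up for the undamped defocusing equation is known for systems with designed potentials [T1]. It is also known for scalar powers [CIP, SWZ], including all large odd powers in every dimension $d\ge4$.

### New results

A *convex potential* is a convex $F:\mathbb R^m\to[0,\infty)$ with $F(0)=0$ and locally Lipschitz gradient. Solutions satisfy Duhamel's formula, with $(u,u_t)$ continuous in $H^1_0\times L^2$. A solution on $[0,T)$ is *regular* if it is bounded on $[0,T']\times\Omega$ for each $T'<T$.

Regular solutions are unique, by Gronwall's inequality. On $\mathbb R^d$ and $\mathbb T^d$, if $F$ is smooth, they are smooth for $t>0$, and up to $t=0$ for $H^\infty$ data. Indeed, Moser's estimate $\|\nabla F(u)\|_{H^s}\le C(\|u\|_\infty)\|u\|_{H^s}$ and Duhamel's formula gain one derivative at a time.

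**Theorem 1.** *Suppose that*

$$d=3,\ \ \mu\ge1,\qquad\text{or}\qquad d\ge4,\ \ \mu^2>2-\frac1{d-2}.$$

*Let $F$ be any convex potential.*

*(a) If $Du_0,u_1\in L^q$ for some $q>d$, then (1) has a global regular solution.*

*(b) For all data with $E<\infty$ there is a solution on $(0,\infty)$ which attains the data in $H^1_0\times L^2$ and satisfies*

$$\|u(t)\|_{L^\infty}\le C_{d,\mu}\,t^{-(d-2)/2}E^{1/2}. \tag{2}$$

*The constant is independent of $F$, $m$ and $\Omega$. On $\mathbb T^d$, subtract the mean of $u$ and replace $t$ by $\min(t,1)$ on the right.*

**Theorem 2.** *Let $\Omega=\mathbb R^d$, $\nabla F(u)=|u|^{p-1}u$ with $p>1$, and $0<\mu<\sqrt2$. Put*

$$\alpha_*=\max\Big\{\tfrac{(d-1)\mu}2,\ (d-2)\mu\sqrt{1-\mu^2/4}\Big\}.$$

*Suppose that $(p-1)(d-2-\alpha_*)<4$, or that $d=4$ and $\mu\ge1$. Then all $H^\infty$ data have global regular solutions.*

Thus every positive viscosity gives a range of supercritical powers that is independent of the data. For $d=3$ and $\mu<1$ the range is $p<\frac{5-\mu}{1-\mu}$.

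**Corollary 3.** *Let $d\in\{3,4\}$ and let $k$ be odd with $s_c>1$. Then*

$$u_{tt}-\Delta u+\sqrt{-\Delta}\,u_t=-u^k$$

*is globally well-posed in real-valued $\mathcal H^s(\mathbb R^d)$ for every $s\ge s_c$.*

By the norm inflation results above, the threshold $s_c$ cannot be lowered.

**Theorem 4.** *Let $0<\mu<\sqrt2$, let $d\ge d_0(\mu)$, and put $m=100(d+1)$. There are a smooth convex potential on $\mathbb R^m$ with $|\nabla^2F(u)|\le C|u|^2$, and $H^\infty(\mathbb R^d)$ data, whose regular solution becomes unbounded in finite time.*

Consequently, **global regularity holds for all convex potentials in all dimensions $d\ge3$ if and only if $\mu\ge\sqrt2$.**

I do not claim uniqueness in Theorem 1(b), optimal thresholds in a fixed dimension, or blow-up for a scalar power.

### Method

The factorization of $\mathcal L$ and the multiplier $Du$ appear, without weights, in [SZ]. The new point is that the resulting energy identity remains dissipative against $|x-x_0|^{-\alpha}$, with $\alpha$ as large as $d-2$ or larger. The nonlinear term is handled by the convexity inequality of Córdoba and Córdoba [CC]. The linear term requires a bound on the weighted numerical range of $D$, in the spirit of Kato [K]. The decay rate follows by Nash's argument [N].

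Theorem 4 uses Tao's idea of designing a nonlinearity that drives a cascade [T1, T2]. The mechanism here is linear amplification in high dimension, which is strong enough to be compatible with convexity.

## 2. A weighted sector inequality

In Sections 2 and 3, $\Omega\subset\mathbb R^d$, and functions are extended by zero.

Let $0<\alpha<d-1$ and $0\le\theta<\pi/2$. Call $(\alpha,\theta)$ *admissible* if every complex-valued $z\in H^1_0(\Omega)$ satisfies

$$\operatorname{Re}\, e^{i\theta}\int\frac{\bar z\,Dz}{|x-x_0|^\alpha}\,dx\ge0\qquad\text{for a.e. }x_0\in\mathbb R^d.$$

Replacing $z$ by $\bar z$ and taking positive combinations shows that admissibility persists when $\theta$ decreases.

**Lemma 5.** *The pair $(\alpha,\theta)$ is admissible in each of these cases.*

*(a) $2\theta=\theta_1+\theta_2$ with $0\le\theta_2\le\theta_1<\pi/2$, and $\alpha\le(d-2)\cos\theta_2+\cos\theta_1$.*

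*(b) $d=3$, and $(\alpha,\theta)$ lies in a certain neighbourhood of $(1,\pi/3)$, independent of $\Omega$.*

*(c) $\Omega=\mathbb R^4$ and $(\alpha,\theta)=(2,\pi/3)$.*

*Proof.* Let $\Psi$ be smooth with $a=\operatorname{Re}\Psi>0$. For $Z\in H^1_{\rm loc}$ and any partial derivative $\partial$,

$$\operatorname{Re}\big(\partial Z\,\partial(\Psi\bar Z)\big)=a\Big|\partial Z+\frac{\partial\bar\Psi}{2a}Z\Big|^2-\frac{|\partial\Psi|^2}{4a}|Z|^2\ \ge\ \big(\partial(\sqrt a\,|Z|)\big)^2-\frac{|\partial\Psi|^2}{4a}|Z|^2. \tag{3}$$

For (a) and (b) we use a rotated extension; in (b), take $\theta_1=\theta_2=\theta$. Put $\zeta=e^{i(\theta_2-\theta_1)/2}$ and $Z(\cdot,y)=e^{-y\zeta D}z$ for $y>0$. Then $Z_{yy}=-\zeta^2\Delta_xZ$. By the spectral theorem, $\nabla_{x,y}Z\in L^2(\mathbb R^{d+1}_+)$ and $\|Z(\cdot,y)\|_2\le\|z\|_2$.

With $r=|(x-x_0,y)|$, for a.e. $x_0$ we have

$$\int\frac{|z||Dz|}{|x-x_0|^{\alpha}}+\iint\Big(\frac{|\nabla_{x,y}Z|^2}{r^{\alpha}}+\frac{|Z|^2}{r^{\alpha+2}}\Big)<\infty. \tag{4}$$

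To see this, integrate in $x_0$ over a ball $B$ centred at $0$. For the last term use $\int_Br^{-\alpha-2}dx_0\le\int_B|(x_0,y)|^{-\alpha-2}dx_0$, which is integrable in $y$ because $\alpha+1<d$.

Fix such an $x_0$ and translate it to $0$. Let $\Phi(x,y)$ be smooth away from $0$ and homogeneous of degree $-\alpha$, with $\Phi(x,0)=|x|^{-\alpha}$. Testing the equation for $Z$ against $e^{i\theta_1}\Phi\bar Z$ gives

$$e^{i\theta}\int\frac{\bar zDz}{|x|^\alpha}=\iint e^{i\theta_1}Z_y\,\partial_y(\Phi\bar Z)+e^{i\theta_2}\nabla_xZ\cdot\nabla_x(\Phi\bar Z). \tag{5}$$

Here and below, (4) allows us to remove cutoffs at $r=0$ and $r=\infty$.

*(a)* Put $c_j=\cos\theta_j$, $\nu=c_1/c_2\le1$ and $b=\alpha/(2c_2)$. Take

$$\varrho^2=|x|^2+\nu y^2,\qquad \Phi=\varrho^{-\alpha},\qquad R=\sqrt\Phi\,|Z|.$$

By (3), the real part of (5) is at least

$$c_2\iint|\nabla_xR|^2+\nu R_y^2-b^2\varrho^{-2}R^2. \tag{6}$$

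The field $(x,\nu y)/\varrho^2$ is tangent to $\{y=0\}$ and has divergence at least $(d-2+\nu)/\varrho^2$. Expanding

$$0\le\iint|\nabla_xR+bxR/\varrho^2|^2+\nu(R_y+byR/\varrho^2)^2$$

therefore gives

$$\iint|\nabla_xR|^2+\nu R_y^2\ge\big(b(d-2+\nu)-b^2\big)\iint\varrho^{-2}R^2.$$

The hypothesis says that $2b\le d-2+\nu$. Hence (6) is nonnegative.

*(b)* Put $s=y/r\in[0,1]$, so that $|\nabla s|^2=(1-s^2)/r^2$. Choose

$$\Psi=e^{i\theta}\Phi=r^{-\alpha}\big(\cos\theta+i(1-s/4)\sin\theta\big),\qquad R=\sqrt a\,|Z|.$$

By (3), the real part of (5) is at least $\iint|\nabla R|^2-A(s)r^{-2}R^2$, where

$$4A(s)=\alpha^2+\tan^2\theta\,\Big(\alpha^2(1-s/4)^2+\frac{1-s^2}{16}\Big).$$

At $(\alpha,\theta)=(1,\pi/3)$ we have $A(s)=\frac{67}{64}-\frac38s$.

The field $\mathbf b=\nabla(\log r+s^2/20)$ on $\mathbb R^4_+$ is tangent to the boundary. Hence $\iint|\nabla R|^2\ge\iint(\operatorname{div}\mathbf b-|\mathbf b|^2)R^2$. For $0\le s\le1$,

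$$r^2(\operatorname{div}\mathbf b-|\mathbf b|^2)=1+\frac{1-4s^2}{10}-\frac{s^2(1-s^2)}{100}\ \ge\ \frac{67}{64}-\frac38s+\frac1{40}.$$

Since $A$ depends continuously on $(\alpha,\theta)$, this proves (b).

*(c)* By density and translation, take $z$ Schwartz and $x_0=0$. Let $h$ be the unitary Fourier transform of $|x|^{-2}z$. Then $-\Delta h=\hat z$, $|h|\lesssim\langle\xi\rangle^{-2}$ and $|\nabla h|\lesssim\langle\xi\rangle^{-3}$. Thus

$$\int|x|^{-2}\bar zDz\,dx=\int\nabla h\cdot\nabla(|\xi|\bar h)\,d\xi.$$

Apply (3) with $\Psi=e^{i\pi/3}|\xi|$ and $R=\sqrt{|\xi|/2}\,|h|$. The resulting lower bound is $\int|\nabla R|^2-|\xi|^{-2}R^2$, which is nonnegative by Hardy's inequality in $\mathbb R^4$. ∎

## 3. The monotonicity formula

For a probability density $\psi\in C_c^\infty(\mathbb R^d)$, put $\phi_\alpha=|x|^{-\alpha}*\psi$. Let $P_h$ be the Poisson kernel of $\mathbb R^d$. Taking Fourier transforms shows that, for $0<\alpha<d-1$,

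$$h^{-1}(\phi_\alpha-P_h*\phi_\alpha)\to c_{d,\alpha}\,\phi_{\alpha+1}\quad\text{uniformly as }h\downarrow0,\qquad c_{d,\alpha}>0.$$

**Lemma 6.** *If $G$ is a convex potential, $w\in H^1_0(\Omega)$ and $\nabla G(w)\in L^2$, then*

$$\int\phi_\alpha\,\nabla G(w)\cdot Dw\ge c_{d,\alpha}\int\phi_{\alpha+1}\,G(w).$$

*Proof.* By subordination to the heat semigroup, the kernel of $e^{-hD}$ lies between $0$ and $P_h$. Convexity, Jensen's inequality and $G(0)=0$ give

$$\nabla G(w)\cdot(w-e^{-hD}w)\ge G(w)-G(e^{-hD}w)\ge G(w)-P_h*G(w).$$

Also $G(w)\le w\cdot\nabla G(w)\in L^1$. Integrate against $\phi_\alpha/h$ and let $h\downarrow0$. ∎

Define $\omega$, $z$ and $\gamma$ by

$$\begin{aligned}
\mu<2:&\quad \omega=\tfrac\mu2+i\sqrt{1-\mu^2/4},& z&=u_t+\bar\omega Du,&\gamma&=1,\\
\mu\ge2:&\quad \omega=\tfrac\mu2+i,& z&=u_t-iDu,&\gamma&=1+\mu^2/2.
\end{aligned}$$

From now on $\theta=\arg\omega$. The density

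$$\mathsf e=\tfrac12|u_t|^2+\tfrac\mu2u_t\cdot Du+\tfrac\gamma2|Du|^2+F(u)$$

is comparable to $|u_t|^2+|Du|^2+F(u)$ and to $|z|^2+F(u)$, with constants depending only on $\mu$. Substituting (1) gives, in both cases,

$$\partial_t\mathsf e=-\operatorname{Re}(\omega\,\bar z\cdot Dz)-\tfrac\mu2\nabla F(u)\cdot Du. \tag{7}$$

For $\mu<2$ this is immediate from $\mathsf e=\frac12|z|^2+F(u)$ and $z_t+\omega Dz=-\nabla F(u)$.

**Proposition 7.** *Let $u$ solve (1), with $u$ regular or $\nabla F$ globally Lipschitz. Put*

$$N_\alpha(t)=\big\||x|^{-\alpha}*\mathsf e(t)\big\|_\infty.$$

*If $(\alpha,\theta)$ is admissible, then $N_\alpha$ is nonincreasing. If $(\alpha,\theta')$ is admissible for some $\theta'>\theta$, then also $N_\alpha(t)\le CEt^{-\alpha}$, where $C=C(d,\mu,\alpha,\theta')$.*

*Proof.* By the spectral theorem, the linear flow is an analytic semigroup on $H^1_0\times L^2$, whose generator has domain $\operatorname{dom}D^2\times\operatorname{dom}D$. The forcing $\nabla F(u)$ is locally Lipschitz in time with values in $L^2$. So $u$ is a classical semigroup solution for $t>0$ [P, §4.3]. Hence (7) holds in $L^1$, and the usual energy inequality gives $\int\mathsf e\le CE$.

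Put $I_\alpha=\int\phi_\alpha\mathsf e$. By (7), admissibility and Lemma 6, $I_\alpha'\le0$. Taking the supremum over $\psi$ proves the first claim.

For the second, write $\omega=ae^{i\theta'}+b$ with $a,b>0$. Apply admissibility to the first part. Apply Lemma 6 to the second, with $w=z$ and $G=\frac12|\cdot|^2$, and to the nonlinear term. This gives

$$I_\alpha'+cI_{\alpha+1}\le0. \tag{8}$$

Hölder's inequality gives $I_\alpha\le(CE)^{1/(\alpha+1)}I_{\alpha+1}^{\alpha/(\alpha+1)}$. Thus $I_\alpha'\le-cE^{-1/\alpha}I_\alpha^{1+1/\alpha}$, and $I_\alpha\le CEt^{-\alpha}$ uniformly in $\psi$. ∎

## 4. Global regularity

### Proof of Theorem 1

**Choice of exponents.** There is $\theta'>\theta$ such that $(\alpha,\theta')$ is admissible for all $\alpha$ slightly larger than $d-2$. For $(d,\mu)=(3,1)$ this is Lemma 5(b).

In all other cases $2(d-2)\cos2\theta+1>0$. Indeed, $2\cos2\theta=\mu^2-2$ if $\mu<2$, and $\theta\le\pi/4$ otherwise. Choose $\theta'>\theta$ satisfying the same inequality, and put

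$$\theta_2=\arg(d-2+e^{2i\theta'}),\qquad\theta_1=2\theta'-\theta_2=\arg\big(1+(d-2)e^{2i\theta'}\big).$$

Then $0\le\theta_2\le\theta_1<\pi/2$, and

$$(d-2)\cos\theta_2+\cos\theta_1=|d-2+e^{2i\theta'}|>d-2.$$

So Lemma 5(a) applies.

**A priori bounds.** Suppose first that $\nabla F$ is globally Lipschitz, so that the solution is global. Since $u=\int_0^\infty e^{-hD}Du\,dh$, we have

$$|u|\le C|x|^{1-d}*|Du|. \tag{9}$$

Split the convolution at radius $r$ and apply Cauchy–Schwarz. Because $\alpha>d-2$,

$$\|u(t)\|_\infty^2\le C\big(r^{\alpha+2-d}N_\alpha(t)+r^{2-d}E\big). \tag{10}$$

Proposition 7, with $r=t$, yields (2).

For data as in (a), (9) shows that $u_0$ is bounded, so $\mathsf e(0)\in L^1\cap L^{q/2}$. Choosing $\alpha<d-2d/q$ makes $N_\alpha(0)$ finite. Then (10) bounds $u$ uniformly for all $t\ge0$.

**The torus.** Regard functions as periodic. Let $\chi(x,y)$ be a real cutoff supported in $r<1/4$ and equal to $1$ near $0$. Let $\phi$ be the periodization of $\chi(x,0)^2|x|^{-\alpha}$.

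Use $\chi^2\Phi$ in (5). The integrand differs from the one for the pair $(\chi Z,\Phi)$ by $O(|Z|^2+|\nabla Z|^2)$ on $\operatorname{supp}\nabla\chi$. The positivity arguments in Lemma 5(a),(b) did not use the equation for $Z$, so they apply to $\chi Z$. Hence

$$\operatorname{Re}\,e^{i\theta'}\int\phi(x-x_0)\,\bar zDz\ge-C\|z\|_{H^{1/2}}^2.$$

Also $D\phi\ge c|x|^{-\alpha-1}-C$ on the fundamental cell. Therefore (8) holds, with weights $\phi*\psi$ and $\operatorname{dist}(x,\mathbb Z^d)^{-\alpha-1}*\psi$, up to an error $C(E+\|D^{1/2}z\|_2^2)$.

Integrating (7) gives $\frac d{dt}\int\mathsf e\le-\frac\mu2\|D^{1/2}z\|_2^2$. So adding a large constant to $\phi$ absorbs the second error, and the weighted energy $I$ satisfies

$$I'+cE^{-1/\alpha}I^{1+1/\alpha}\le CE.$$

It follows that $I\le\max(I(0),CE)$ and $I\le CE\min(t,1)^{-\alpha}$. Estimate (9) holds for $u$ minus its mean, and the mean changes at speed at most $\sqrt{2E}$. This gives the required bounds.

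**General $F$.** Use the Moreau envelopes

$$F_n(u)=\min_v\big(F(v)+\tfrac n2|u-v|^2\big).$$

They are convex potentials with globally Lipschitz gradients. Moreover $F_n\uparrow F$, $|\nabla F_n|\le|\nabla F|$, and $\nabla F_n\to\nabla F$ locally uniformly.

The corresponding solutions $u^{(n)}$, with the given data, obey the energy bound and the bounds above uniformly in $n$. A subsequence converges in $C_{\rm loc}([0,\infty);L^2_{\rm loc})$ to some $u$. On compact subintervals of $(0,\infty)$, the forces $\nabla F_n(u^{(n)})$ are bounded in $L^2$ and converge weakly to $\nabla F(u)$. So Duhamel's formula passes to the limit, and $u$ satisfies (2) and has energy at most $E$. For data as in (a), this argument works up to $t=0$, which proves (a).

It remains to check the initial data in (b). Multiplying the equation by $u^{(n)}$ bounds $\int_0^1\!\int u^{(n)}\cdot\nabla F_n(u^{(n)})$ uniformly in $n$. For every $R>0$, convexity gives

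$$R|\nabla F_n(w)|\le w\cdot\nabla F_n(w)+\max_{|v|\le R}F(v).$$

Thus the forces are uniformly integrable on bounded subsets of $(0,1)\times\Omega$. Testing the equation now gives $u_t(t)\rightharpoonup u_1$ as $t\downarrow0$. Also $u(t)\to u_0$ in $L^2$. The energy inequality and Fatou's lemma upgrade this to strong convergence in $H^1_0\times L^2$. ∎

### Proof of Theorem 2

Here $\omega=e^{i\theta}$ with $\pi/4<\theta<\pi/2$, and $\mathcal L=(\partial_t+\omega D)(\partial_t+\bar\omega D)$. The Duhamel kernel is

$$W(t)=t\int_0^1P_{t\zeta_\sigma}\,d\sigma,\qquad\zeta_\sigma=\sigma\omega+(1-\sigma)\bar\omega,\qquad P_\zeta(x)=\frac{c_d\,\zeta}{(\zeta^2+|x|^2)^{(d+1)/2}}.$$

We have $\cos\theta\le|\zeta_\sigma|\le1$, and

$$\big|\zeta^2+|x|^2\big|\ge\sin2\theta\,\max(|\zeta|^2,|x|^2)\qquad\text{for }|\arg\zeta|\le\theta. \tag{11}$$

Hence $|W(t)|\le CtP_t$. Picard iteration in $L^2\cap L^\infty$ gives a regular solution, which continues as long as it stays bounded.

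By Lemma 5(a), with $\theta_1=\theta_2$ or $\theta_1\uparrow\pi/2$, the pair $(\alpha,\theta)$ is admissible for $0<\alpha<\alpha_*$. If $d=4$ and $\mu\ge1$, Lemma 5(c) allows $\alpha=2$. In either case we can take $\alpha>d-2-\frac4{p-1}$.

Proposition 7 bounds $|x|^{-\alpha}*|u|^{p+1}$. Since $P_s(x)\le Cs^{\alpha-d}|x|^{-\alpha}$, Jensen's inequality gives

$$\|P_s*|u(t)|^p\|_\infty\le Cs^{-b},\qquad b=\frac{(d-\alpha)p}{p+1}<\frac{2p}{p-1}.$$

For $s\le T$ we may increase $b$ so that $2<b<\frac{2p}{p-1}$. Let $A$ be the supremum of $|u|$ up to a time $T'\le T$ within the lifespan. Duhamel's formula gives

$$A\le C_T+C_T\int_0^Ts\min(A^p,s^{-b})\,ds\le C_T+C_TA^{p(1-2/b)}.$$

The last exponent is less than $1$, so $A$ is bounded independently of $T'$. ∎

### Proof of Corollary 3

The local theory is the standard Fujita–Kato argument. For $t\le1$ and $b\ge a$, the linear flow maps $\mathcal H^a$ to $\mathcal H^b$ with norm $O(t^{a-b})$. The product law $H^a\cdot H^b\subset H^{a+b-d/2}$, valid for $a,b<d/2$ and $a+b>0$, gives

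$$\|w_1\cdots w_k\|_{H^{s_c-2+k\varepsilon}}\lesssim\prod_i\|w_i\|_{H^{s_c+\varepsilon}},\qquad0<\varepsilon<\tfrac2{k-1}.$$

For $s=s_c$, take $\varepsilon<1/k$ and use the norm $\sup_{t\le T}t^\varepsilon\|(u,u_t)\|_{\mathcal H^{s_c+\varepsilon}}$. This norm of the linear solution tends to $0$ with $T$, and

$$\int_0^t(t-t')^{-1+(k-1)\varepsilon}\,t'^{-k\varepsilon}\,dt'=Ct^{-\varepsilon}.$$

So the Duhamel map is a contraction, and the same estimate gives continuity in $\mathcal H^{s_c}$. For $s>s_c$, no time weight is needed.

For $t>0$, the product estimate improves regularity from $s_c+\varepsilon$ to any index below $s_c+k\varepsilon$. Iterating, and using the algebra property above $d/2$, puts the solution in $H^\infty$. Theorem 2 continues it globally. Continuous dependence on finite intervals follows by iterating the local theory. ∎

## 5. Blow-up below $\sqrt2$

For $\mu<\sqrt2$, the linear flow can amplify the supremum norm by a factor exponential in $d$. A very weak force can therefore produce a wave of size one. We arrange for each wave, near its peak, to exert such a force on another component at a smaller scale. The coupling is weak enough that a small mass term makes the potential convex.

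### 5.1. Parameters and linear estimates

Fix $0<\mu<\sqrt2$. Then $t_*=-\cos2\theta$ and $\kappa=\sin2\theta$ both lie in $(0,1)$. Put

$$n=\tfrac{d-1}2,\qquad\delta=\kappa^n,\qquad\Lambda=e^{\sqrt d},$$

$$K=\Lambda^{1/10},\qquad\eta=\Lambda^{-11},\qquad\epsilon=\delta\Lambda^{12},\qquad\rho=\Lambda^{-30},\qquad M=50.$$

Write $A\lessapprox B$ if $A\le d^CB$, where $C$ depends only on $\mu$. We take $d$ large, so that $d^C\ll\Lambda^c$ and $\delta\Lambda^C\ll1$ for the fixed constants $c,C>0$ that occur. The symbol $\partial$ now denotes the space-time gradient.

**Lemma 8.** *Suppose $(\mathcal L+\lambda)w=h$ on a time interval of length $\ell$, with zero initial data and $0\le\lambda\ell^2\le1$. Then*

$$\ell^{-1}\|w\|_\infty+\|\partial w\|_\infty\lessapprox\delta^{-1}\|h\|_{L^1_tL^\infty_x}.$$

*The difference between $w$ and the solution for $\lambda=0$ obeys this bound with an extra factor $\lambda\ell^2$.*

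*Proof.* By (11) and $c_d|S^{d-1}|\le C\sqrt d$, for $|\arg\zeta|\le\theta$ we have

$$\|P_\zeta\|_1+|\zeta|\,\|\nabla_{\zeta,x}P_\zeta\|_1\lessapprox\delta^{-1}.$$

Apply this termwise to the kernel of $\sum_k(-\lambda)^k\mathcal L^{-k-1}$, which is

$$\sum_{k\ge0}\frac{(-\lambda)^kt^{2k+1}}{k!^2}\int_0^1\sigma^k(1-\sigma)^kP_{t\zeta_\sigma}\,d\sigma.\qquad∎$$

Put $Y_*=(t_*,0)$, and regard $\mathbb C^{1+d}$ as a real Euclidean space.

**Lemma 9.** *There are smooth $V,g:(-\infty,1]\times\mathbb R^d\to\mathbb C^{1+d}$ with the following properties.*

1. *$V=0$ for $t\le1/d$, and $\operatorname{supp}g\subset[1/d,2/d]\times\{|x|\le3\}$.*
2. *$\|V\|_{C^2}\lessapprox1$ and $\|g\|_{C^2}\lessapprox\delta$. Also $|V|\lessapprox\delta$ for $t\le3/d$.*
3. *$\|(\mathcal L+\epsilon)^{-1}g-V\|_{C^1}\lessapprox\epsilon$.*
4. *The vector $a_*=V(Y_*)$ has length $1$, and $|V(Y)-a_*|\ge c_\mu\min(1,|Y-Y_*|^2)$.*
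5. *There is a real-linear map $\Pi:\mathbb C^{1+d}\to\mathbb R^{1+d}$ with $\|\Pi\|\le1$ and $\Pi\,\partial V(Y_*)=\mathrm{Id}$.*

*Proof.* For $Y=(t,x)$ with $0\le t\le1$, put

$$\zeta=\bar\omega+t\omega,\qquad\Xi=\zeta^2+|x|^2,\qquad U_0=\kappa^{2n}\,\Xi^{-n},\qquad U=(U_0,\nabla_xU_0).$$

The function $U_0$ is a constant multiple of the kernel of $D^{-1}e^{-\zeta D}$. Hence $(\partial_t+\omega D)U=0$. We compute

$$|\zeta|^2=\kappa^2+(t-t_*)^2,\qquad\operatorname{Re}\zeta^2=2t-t_*(1+t^2),\qquad\operatorname{Im}\zeta^2=-\kappa(1-t^2).$$

The function $\operatorname{Re}\zeta^2$ is increasing and vanishes at some $t_1\in(0,t_*)$. For $t\ge t_1$ we have $|\Xi|^2=|\zeta|^4+2|x|^2\operatorname{Re}\zeta^2+|x|^4$, a sum of nonnegative terms. For $t\le t_1$,

$$|\Xi|\ge\kappa(1-t_1^2)=|\zeta(t_1)|^2>\kappa^2.$$

So $|\Xi|$ has a unique, nondegenerate minimum $\kappa^2$ at $Y_*$, and

$$|\Xi|\ge\kappa^2(1+c_\mu|Y-Y_*|^2).$$

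In particular $|U_0|\le(1+c_\mu|Y-Y_*|^2)^{-1}$, and the derivatives of $U_0$ of order at most four are $\lessapprox|U_0|$. For $t\le3/d$, the formula for $\operatorname{Im}\zeta^2$ gives $|U_0|\le2\delta$. For $|x|\ge2$ we have $|\Xi|\ge1$, so $|U_0|\le\delta^2$.

Let $V=\chi(t)U$, where $\chi$ is a rescaled cutoff rising from $0$ to $1$ on $[1/d,2/d]$. Then

$$\mathcal LV=\chi''U+(1-\bar\omega^2)\chi'U_t.$$

Let $g$ be $\mathcal LV$ times a spatial cutoff equal to $1$ for $|x|\le2$ and to $0$ for $|x|\ge3$. Properties 1, 2 and 4 follow. Since $|g-\mathcal LV|\lessapprox\delta^2$, Lemma 8 gives property 3.

Finally, the columns of $\partial U(Y_*)$ are orthogonal, with lengths $2n/\kappa$ and $2n/\kappa^2$. This gives property 5. ∎

### 5.2. The potential

Write $u=(u^0,\dots,u^{M-1})$, with *blocks* $u^j\in\mathbb C^{1+d}$ indexed modulo $M$. For $j\ge0$ put

$$T_j=t_*\sum_{0\le i<j}\Lambda^{-i},\qquad Y_j=\Lambda^j(t-T_j,x),\qquad v_j=\Lambda^{-j}u^j.$$

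Set $T_{-1}=0$ and $v_{-1}=0$. Then $T_j\uparrow T_\infty<1$ and $Y_{j+1}=\Lambda(Y_j-Y_*)$.

Along a solution, we regard $v_j$ as a function of $Y_j$. In these *$j$-units*, a force on the block $u^j$ is divided by $\Lambda^{3j}$.

Fix a smooth convex $Q:[0,\infty)\to[0,\infty)$ with $Q=0$ on $[0,\frac14]$ and $Q'=\frac12$ on $[\frac12,\infty)$. Let $\tau(b)$ be $b$ times a rescaled cutoff, so that $\tau(b)=b$ for $|b|\le\eta$ and $\tau(b)=0$ for $|b|\ge2\eta$. Define functions of $u\in\mathbb R^m$ by

$$G_j=\epsilon\rho^2\Lambda^{4j}\,Q\big(|v_{j-1}|^2+\rho^{-2}|v_j|^2\big)\quad(j\ge0),\qquad H_j=-\Lambda^{4j}\varphi_j(v_{j-1})\cdot\tau(v_j)\quad(j\ge1).$$

The smooth maps $\varphi_j$ will be chosen inductively, subject to

$$\operatorname{supp}\varphi_j\subset\{|a-a_*|\le2\Lambda^{-1/2}\},\qquad|\varphi_j|\le K\delta,\quad|d\varphi_j|\le K\delta\Lambda,\quad|d^2\varphi_j|\le K\delta\Lambda^{18}. \tag{12}$$

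Each $G_j$ is convex, and $|\nabla^2G_j|\lessapprox\epsilon\Lambda^{2j}$. On $\operatorname{supp}H_j$ we have $|v_{j-1}|^2>\frac12$, so $G_{j-1}$ and $G_j$ are quadratic there. For a variation $(\dot a,\dot b)$ of $(v_{j-1},v_j)$, the Hessian forms on this set satisfy

$$\begin{aligned}
\Lambda^{-4j}\nabla^2(G_{j-1}+G_j)&\ge\delta\big(\Lambda^8|\dot a|^2+\Lambda^{12}|\dot b|^2\big),\\
\Lambda^{-4j}|\nabla^2H_j|&\lessapprox K\delta\big(\Lambda^7|\dot a|^2+\Lambda|\dot a||\dot b|+\Lambda^{11}|\dot b|^2\big).
\end{aligned}$$

Hence $\frac12(G_{j-1}+G_j)\pm H_j$ is convex, and $|\nabla^2H_j|\lessapprox\epsilon\Lambda^{2j}$. It follows that

$$F=\sum_{j\ge0}G_j+\sum_{j\ge1}H_j=\tfrac12G_0+\sum_{j\ge1}\Big(\tfrac12(G_{j-1}+G_j)+H_j\Big)$$

is convex. Both $G_j$ and $H_j$ vanish for $|u|\le\rho\Lambda^j/4$. So the sum is locally finite, and $F$ is a smooth convex potential with $|\nabla^2F(u)|\le C|u|^2$.

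### 5.3. The induction

At each stage we first prescribe a force, and then show that it equals $-\nabla H_j(u)$ for a suitable $\varphi_j$.

Let $\iota$ be a smooth compactly supported function on matrices, with $\|\iota\|_{C^1}\lessapprox1$ and $\iota(J)=J^{-1}$ when $|J-\mathrm{Id}|\le\frac12$ in the Hilbert–Schmidt norm. Put $\mathcal N_0=0$. For $j\ge1$, let $\mathcal N_j$ have two nonzero blocks:

$$\mathcal N_j^{\,j}=\Lambda^{3j}g(Y_j),\qquad\mathcal N_j^{\,j-1}=\Lambda^{3j+2}\big((\partial g)(Y_j)\,\iota(J)\,\Pi\big)^{T}\tau(v_j),\qquad J=\Pi\,\frac{\partial v_{j-1}}{\partial Y_{j-1}}.$$

Let $\mathbf g$ be the force $g(t,x)$ acting on block $0$. Given $\varphi_1,\dots,\varphi_{j-1}$, put $F_j=\sum_{i=0}^{j+1}G_i+\sum_{i=1}^{j-1}H_i$ and solve

$$\mathcal Lu+\nabla F_j(u)=\mathbf g+\mathcal N_j\quad(t\le T_{j+1}),\qquad u=0\quad(t\le0). \tag{S$_j$}$$

As a function of $(t,x,u,\partial u)$, the nonlinearity has bounded derivatives of every positive order. At $(u,\partial u)=0$ it has compact support in $t>0$. The kernel bounds of Lemma 8 apply in $L^2$ as well as $L^\infty$. Picard iteration and differentiation of the equation therefore give a unique solution, with all derivatives bounded in $L^2\cap L^\infty$.

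**Proposition 10.** *For every $j\ge0$, the solution of $(\mathrm S_j)$ satisfies the following bounds on $t\le T_{j+1}$, for all $i\ge0$, with norms taken in $Y_i$:*

$$\begin{aligned}
\|v_i\|_{C^1}&\le\rho/4&&\text{for }t\le T_{i-1},&&\text{(A)}\\
\|v_i-V\|_{C^1}&\le\eta/2&&\text{for }t\le T_{i+1},&&\text{(B)}\\
\|v_i-V\|_{C^1}&\le\Lambda^{-3/4}&&\text{for }t\le T_{i+M-1}.&&\text{(C)}
\end{aligned}$$

*If $j\ge1$, it extends the solution of $(\mathrm S_{j-1})$, and there is $\varphi_j$ satisfying (12) with $\mathcal N_j=-\nabla H_j(u)$ for $t\le T_{j+1}$.*

*Proof.* Assume the proposition at all earlier stages. All times below are at most $T_{j+1}$.

**Step 1: extension.** Let $j\ge1$. For $t\le T_j$, the previous solution has $|v_j|\le\eta/2$ and $|v_{j+1}|\le\rho/4$, so $\nabla G_{j+1}(u)=0$. Also $\mathcal N_j=0$ there, and $\mathcal N_{j-1}=-\nabla H_{j-1}(u)$ if $j\ge2$. Thus the previous solution solves $(\mathrm S_j)$ for $t\le T_j$, and uniqueness gives the extension. In particular, $u$ solves $(\mathrm S_l)$ on $[T_l,T_{l+1}]$ for each $l\le j$.

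**Step 2: the equation for one block.** Fix $i$ and let $t\in[T_{i-1},T_{i+M-1}]$. Use $(\mathrm S_l)$ on each $[T_l,T_{l+1}]$. The terms acting on block $i$ then have index $i$, index $i+1$, or index at most $i+1-M$. In $i$-units their forces are as follows.

- $G_i$ gives $-2\epsilon Q'v_i=-\epsilon v_i+O(\epsilon\rho)$, since $Q'\ne\frac12$ implies $|v_i|\le\rho$.
- $G_{i+1}$ gives $O(\Lambda^4\epsilon\rho^2|v_i|)$.
- The older terms together give $O(\epsilon\Lambda^{-2M}|v_i|+K\delta\Lambda^{-3M})$.
- Up to time $T_{i+1}$, the only other force is $g(Y_i)$.
- After $T_{i+1}$, the forces from $H_i$ and from $H_{i+1}$ or $\mathcal N_{i+1}$ are $\lessapprox K\delta(1+\Lambda^5\eta)$.

Consequently

$$(\mathcal L+\epsilon)v_i=g+r_1+r_2,\qquad|r_1|\lessapprox\epsilon\rho(1+|v_i|),\qquad|r_2|\lessapprox K\delta\,\mathbf 1_{t\ge T_{i+1}}. \tag{13}$$

**Step 3: proof of (A)–(C).** We induct on $i$. Let $w$ be the response under $\mathcal L^{-1}$, in $i$-units, to the forces exerted on block $i$ before $T_{i-1}$. If $i<M$, then $w=0$.

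Otherwise these forces act on the intervals $[T_{i'-1},T_{i'+M-1}]$, for $i'=i-M,i-2M,\dots$. By (13) and (C) for $i'$, each is $\lessapprox\epsilon$ in $i'$-units. In those units, $[T_{i'-1},T_\infty]$ has length at most $\Lambda$. Lemma 8 and rescaling give

$$\|w\|_{C^1}\lessapprox\sum_{i'}\Lambda^{i'-i}\,\delta^{-1}\epsilon\Lambda^2\lessapprox\Lambda^{-36}.$$

Since $v_i=w$ for $t\le T_{i-1}$, this proves (A).

The function $v_i-w$ has zero data at $T_{i-1}$, and solves (13) with the additional force $-\epsilon w$. By Lemma 8 and property 3 of Lemma 9, for $t\le T_{i+1}$,

$$\|v_i-V\|_{C^1}\lessapprox\epsilon+\Lambda^{14}\rho\,(1+\|v_i\|_\infty).$$

Here $\Lambda^{14}\rho=\Lambda^{-16}$ and $\|V\|_\infty\lessapprox1$. Absorbing the term containing $v_i-V$ proves (B).

In $i$-units, $[T_{i+1},T_\infty]$ has length at most $\Lambda^{-1}$. So $r_2$ adds an error $\lessapprox K\Lambda^{-1}$, which proves (C).

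**Step 4: second derivatives.** Let $j\ge1$, and work in the original units. The interval $[T_l,T_{l+1}]$ has length at most $\Lambda^{-l}$. On it, (B) and (C) give $|\partial u|\lessapprox\Lambda^{2l}$. For $1\le l<j$, replace $\mathcal N_l$ by $-\nabla H_l(u)$. The potential terms on this interval then have Hessian $\lessapprox\epsilon\Lambda^{2l+2}$.

On the last interval, $|\partial J|\lessapprox\Lambda^{2-2j}|\partial^2u|$, so

$$|\partial\mathcal N_j|\lessapprox\delta\Lambda^{4j+2}+\delta\eta\Lambda^{j+4}|\partial^2u|.$$

Lemma 8, applied to $\partial u$, now gives

$$\|\partial^2u\|_\infty\lessapprox\delta^{-1}\epsilon\Lambda^{3j+2}+\eta\Lambda^4\|\partial^2u\|_\infty.$$

The last term can be absorbed. In $(j-1)$-units we obtain

$$\|\partial^2v_{j-1}\|_\infty\lessapprox\Lambda^{17}. \tag{14}$$

**Step 5: construction of $\varphi_j$.** Consider the space-time sets

$$\mathcal R=\big\{Y_j\in(0,3/d)\times B(0,4)\big\}\ \subset\ \mathcal B=\big\{|Y_{j-1}-Y_*|<\Lambda^{-1/5},\ t\le T_{j+1}\big\}.$$

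By (C) and Lemma 9, $|J-\mathrm{Id}|\le\frac12$ on the convex set $\mathcal B$. Hence $\Pi v_{j-1}$ is injective on $\mathcal B$, and maps $\mathcal R$ diffeomorphically onto an open set. On that open set define $\tilde\varphi$ by

$$\tilde\varphi(\Pi v_{j-1})=g(Y_j),$$

and extend it by zero. It is smooth, because $g(Y_j)$ has compact support in $\mathcal R$.

Put $\varphi_j(a)=\beta(a)\tilde\varphi(\Pi a)$, where $\beta$ is a rescaled cutoff equal to $1$ for $|a-a_*|\le\Lambda^{-1/2}$ and to $0$ for $|a-a_*|\ge2\Lambda^{-1/2}$. The chain rule and (14) give

$$|\varphi_j|\lessapprox\delta,\qquad|d\varphi_j|\lessapprox\delta\Lambda,\qquad|d^2\varphi_j|\lessapprox\delta\Lambda^{18}.$$

The implicit constants do not depend on $j$, so (12) holds.

On $\mathcal R$ we have $|v_{j-1}-a_*|<\Lambda^{-1/2}$ by (C). We also have $|v_j|<\eta$, by (B) and property 2. So $\beta=1$ and $\tau=\mathrm{Id}$ near the relevant values, and

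$$\varphi_j(v_{j-1})=g(Y_j),\qquad d\varphi_j(v_{j-1})=\Lambda(\partial g)(Y_j)J^{-1}\Pi.$$

These identities give $-\nabla H_j(u)=\mathcal N_j$ on $\mathcal R$.

Outside $\mathcal R$ we have $\mathcal N_j=0$. Suppose that $v_{j-1}\in\operatorname{supp}\varphi_j$ at some point. By (C), $|V(Y_{j-1})-a_*|\le3\Lambda^{-1/2}$ there, so property 4 places the point in $\mathcal B$. Injectivity of $\Pi v_{j-1}$ then places it in $\mathcal R$. Thus $\nabla H_j(u)=0$ outside $\mathcal R$ as well. ∎

### Proof of Theorem 4

Proposition 10 defines all the $\varphi_j$, and hence the convex potential $F$. It also gives a smooth function $u$ on $t<T_\infty$ with

$$\mathcal Lu+\nabla F_j(u)=\mathbf g\qquad\text{for }t\le T_j.$$

The series for $F$ is locally finite, so letting $j\to\infty$ gives $\mathcal Lu+\nabla F(u)=\mathbf g$.

Since $\mathbf g=0$ for $t\ge2/d$, the function $u$ is a regular solution of (1) on $[3/d,T_\infty)$, with $H^\infty$ data at time $3/d$. By (B),

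$$|u(T_{j+1},0)|\ge\Lambda^j|v_j(Y_*)|\ge\Lambda^j/2\longrightarrow\infty,$$

while $T_{j+1}\uparrow T_\infty<1$. ∎
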